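# The Cai-Fürer-Immerman query is in Choiceless Polynomial Time over all base graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Cai-Fürer-Immerman (CFI) query is the standard benchmark for logics inside polynomial time. Choiceless Polynomial Time (CPT) is known to define it when the base graph is ordered, is preordered with small colour classes, or has linear degree. For the remaining case, Pago proposed a route to a lower bound through symmetric XOR-circuits. We settle the question in the opposite direction: a single CPT-program decides the CFI-query over all connected base graphs, with no order and no bound on the degree. The main step is a choiceless construction, for any connected graph with $n$ vertices and maximum degree $d$, of $(2^dn)^{O(1)}$ vertex sets along which the vertex set can be split in two repeatedly, down to singletons. The proof uses consequences of the classification of finite simple groups.

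## 1 Introduction

*Choiceless Polynomial Time* with counting [2, 3] is a model of computation on unordered structures. A program may build polynomially many hereditarily finite sets, but it can never pick an arbitrary element of a set. A recent preprint shows that CPT does not capture polynomial time, using a linear-consistency query over $\mathbb F_3$ [11]. This does not decide the status of the classical test problem, the *CFI-query* [4], whose definability in CPT was asked in [3].

Dawar, Richerby and Rossman defined the CFI-query over ordered base graphs [5]. Pakusa, Schalthöfer and Selman extended this to preorders with colour classes of logarithmic size, and to base graphs of linear degree [14]. Pago showed that such preorders cannot be defined on hypercubes [12]. The main theorem of his later paper [13] says that any *CFI-symmetric* and *super-symmetric* algorithm for the query yields small symmetric XOR-circuits. He also excluded a more restricted kind of circuit over hypercubes. The aim of that work was to prove that the unordered CFI-query is not in CPT.

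#### Results

Where [13] gives a necessary condition for one kind of algorithm, we decide definability itself, for every class of base graphs.

**Theorem 1 (Main Theorem).** *There is a CPT-program that decides the CFI-query over all connected base graphs.*

A *splitting family* on a set $V$ is a set $\mathcal F$ of non-empty subsets of $V$ such that $V\in\mathcal F$ and every member with more than one element is the disjoint union of two members. We deduce Theorem 1 from the following statement.

**Theorem 2.** *There is a choiceless algorithm which, given a connected graph with $n$ vertices and maximum degree $d$, constructs a splitting family on its vertex set in time $(2^dn)^{O(1)}$.*

The exponential dependence on $d$ is necessary. On the complete graph, a splitting family contains a set of size between $n/3$ and $2n/3$, and by symmetry it contains all such sets of that size. The dependence is also affordable, because the CFI-graph has at least $\max(n,2^{d-1})$ vertices.

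A splitting family can be read as a fully symmetric circuit. It has XOR-gates of fan-in two, and gates of a second kind that identify values known to be equal. The circuits of [13] lack the second kind, so our results do not contradict the theorems proved there.

#### Related work

The two-element parity objects of Section 3 go back to [5]. Section 4 adapts the canonisation framework of Schweitzer and Wiebking [16] and Luks's dynamic programming over subsets [10]. A choiceless algorithm cannot store a coset by a representative, so we use minimal trellises of rectangular codes [8] instead.

Working outwards through a graph while controlling composition factors is Luks's idea [9]. That primitive groups with restricted composition factors are small goes back to Babai, Cameron and Pálfy [1]. Their bound is polynomial only for fixed $d$, and most of our work goes into handling unbounded $d$. We also use the classical commutator argument for subdirect products of perfect groups (Ribet's lemma) and the averaging argument behind Shearer's inequality.

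## 2 Preliminaries

#### Choiceless algorithms

$\mathrm{HF}(B)$ is the set of hereditarily finite objects over the atoms $B$. The size $\|x\|$ of an object is the size of its transitive closure. A *choiceless algorithm* is a program with counting in the sense of [2, 3]. Its time counts both steps and objects created.

Such programs can run a subroutine for all elements of a set in parallel, form quotients and connected components, and evaluate recursions with memoisation. They can build the power set of $B$ in time $2^{O(|B|)}$. On *ordered* data, such as objects in $\mathrm{HF}([n])$, they simulate every deterministic algorithm with polynomial overhead. Objects built earlier may serve as atoms later, so the costs of successive constructions add up. Logarithms are binary.

#### Permutation groups

$G_{(P)}$ denotes a pointwise stabiliser, and $G^\infty$ the last term of the derived series. A simple group *occurs* in $G$ if it is a composition factor. We call $G\le\mathrm{Sym}(Y)$ *primitive* if $|Y|\ge2$ and $G$ preserves only the two trivial partitions. This includes the trivial group on two points. Non-trivial normal subgroups of primitive groups are transitive. We use the following known facts.

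- **(G1)** A primitive group of degree $n$ that does not contain $\mathrm{Alt}_n$ has order less than $4^n$ [15].
- **(G2)** A primitive solvable group has a *base* of four points, that is, four points with trivial pointwise stabiliser [17]. The same follows for a solvable normal subgroup $R\neq1$ of a primitive group. Indeed, $R=V\rtimes R_0$ is affine, and $R_0$ is completely reducible by Clifford's theorem. Take a base of three vectors in each irreducible summand, add these triples up, and include $0$.
- **(G3)** A non-abelian finite simple group $T$ is 2-generated, and $\mathrm{Out}(T)$ is solvable. A subdirect product of copies of $T$ is a direct product of diagonals. Hence, if both projections of $H\le\mathrm{Aut}(T)^2$ contain $T$, then either $H\ge T\times T$ or both projections are injective.
- **(G4)** If a primitive group has non-abelian socle $T^r$ with $r\ge2$, then either its degree is at least $|T|^{r/2}$, or a point stabiliser in $T^r$ is a product of proper subgroups of the $r$ factors (O'Nan–Scott, see [6]).

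For groups given by generators on an ordered set, the following can be computed in polynomial time: orders, pointwise stabilisers, block systems, socles, chief series, the simple factors and centralisers of non-abelian chief factors, and the natural actions of alternating factors (see [18]). Three further lemmas that concern only groups are proved in the appendix.

## 3 From splitting families to the CFI-query

Let $G=(V,E)$ be connected and let $S\subseteq V$. The CFI-graph $\mathfrak G^S$ has two adjacent vertices $e_0,e_1$ for each $e\in E$. For each $v\in V$ it has a vertex $v^X$ for every set $X$ of edges at $v$, where $|X|$ is odd if $v\in S$ and even otherwise. For each edge $e$ at $v$, the vertex $v^X$ is adjacent to $e_1$ if $e\in X$, and to $e_0$ otherwise. The CFI-query asks whether the input graph is isomorphic to some $\mathfrak G^S$ with $|S|$ even.

The gadgets can be recovered from the bare graph. Start with an adjacent pair $E_0$, and let $E_{t+1}=E_t\cup N(N(E_t)\setminus E_t)$. If $E_0$ is an edge gadget, the limit is the union of all edge gadgets. For $|V|\ge3$, two remaining vertices lie in the same vertex gadget exactly if they are adjacent to the same edge gadgets. We try all starting pairs, discard those that do not give a CFI-decomposition, and accept if one of the others is even.

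**Proposition 3.** *Given $\mathfrak G^S$, its gadgets, and a splitting family $\mathcal F$ on $V$, the parity of $|S|$ can be computed choicelessly in time polynomial in $|\mathfrak G^S|+|\mathcal F|$.*

*Proof.* For $A,C\in\mathcal F$, an *assignment* selects a vertex $e_i$ for each ordered pair $(u,v)\in A\times C$ with $e=\{u,v\}\in E$. Its *value* is the sum of the selected indices modulo 2. The program cannot see values, but it can compare two assignments by counting where they differ.

By induction on $|A|+|C|$, we construct a two-element set $P(A,C)$ whose elements have the values $0$ and $1$. For each splitting $A=A_1\uplus A_2$ in $\mathcal F$, we also construct the map $P(A_1,C)\times P(A_2,C)\to P(A,C)$ that adds values, and likewise for each splitting of $C$.

If $A$ or $C$ is a singleton, there are only polynomially many assignments. Give a pair (assignment, bit) the sum of the two values. Let $P(A,C)$ consist of the two classes of pairs of equal value. Addition joins the assignments and adds the bits.

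Otherwise, a *row term* is a splitting $(A_1,A_2)$ of $A$ together with elements $r_i\in P(A_i,C)$. Its value is the sum of their values. *Column terms* $(C_1,C_2,c_1,c_2)$ are defined symmetrically. Join a row term to a column term if there are $t_{ij}\in P(A_i,C_j)$ with $r_i=t_{i1}+t_{i2}$ and $c_j=t_{1j}+t_{2j}$.

A $2\times2$ matrix over $\mathbb F_2$ with prescribed row and column sums exists exactly if the two totals agree. So two terms are joined exactly if they have the same value. The resulting graph has two components. They form $P(A,C)$, and addition sends a term to its component.

The same induction gives the value-preserving maps $t\mapsto t^\top$ from $P(A,C)$ to $P(C,A)$. Let $\alpha(\{v\})\in P(\{v\},V)$ be represented by the neighbourhood of any $v^X$, with bit $0$. Adding along splittings gives $\alpha(V)\in P(V,V)$, whose value is $|S|\bmod 2$.

Next we find the element $\zeta(A)\in P(A,A)$ of value $0$. For a singleton, it is represented by the empty assignment with bit $0$. For $A=A_1\uplus A_2$, it is $(\zeta(A_1)+t)+(t^\top+\zeta(A_2))$, for any $t\in P(A_1,A_2)$. All alternatives give the same element, so no choice is made. Finally, $|S|$ is even if and only if $\alpha(V)=\zeta(V)$. ∎

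## 4 Canonising hereditarily finite sets over few atoms

Let $|B|=n$. An *ordering* of $B$ is a bijection $\beta:[n]\to B$, which we read as a word. A *coset* is a set of orderings $\Lambda=\beta G$ with $G\le\mathrm{Sym}_n$. Its *trellis* is its minimal deterministic automaton. We store each state as the set of its pairs (letter, successor), so a trellis is an object in $\mathrm{HF}(B)$.

Cosets are *rectangular*: if $uv$, $uv'$ and $u'v$ lie in $\Lambda$, then so does $u'v'$. If we cut the words after the set $P$ of initial positions, then $\Lambda$ falls into rectangles of prefixes and suffixes, one for each state. The number of states at this cut is therefore
$$[G:G_{(P)}G_{([n]\setminus P)}].\tag{1}$$

**Lemma 4** (see Appendix). *For every $G\le\mathrm{Sym}_n$, the positions can be reordered so that (1) is $2^{O(n)}$ for all initial segments $P$.*

**Lemma 5.** *(a) The trellis of a coset can be computed choicelessly in polynomial time from any layered nondeterministic automaton for it. (b) Given $\sigma\in\mathrm{Sym}_n$, the trellis of $\Lambda\sigma$ can be computed from that of $\Lambda$ in time polynomial in the sizes of both.*

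*Proof.* (a) Remove useless states. Two states belong to the same rectangle exactly if some state shares a prefix with the first and a suffix with the second. Decide this by reachability in the product automaton, and merge such states.

(b) Move the required first position to the front by adjacent swaps, then the second position, and so on. A swap is performed by an automaton that remembers one letter, followed by (a). Up to one position, every intermediate cut is the union of a cut of the new order and a cut of the old order. Fixing letters does not increase the number of states at a cut. So the intermediate widths are at most $n$ times the product of the two given widths. ∎

**Lemma 6.** *Given $x\in\mathrm{HF}(B)$, a choiceless algorithm computes in time $2^{O(n)}\|x\|^{O(1)}$ an isomorphic copy $x^*\in\mathrm{HF}([n])$ and the trellis of $\Lambda(x)=\{\beta\mid\beta(x^*)=x\}$. This trellis has size $2^{O(n)}$.*

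Since the algorithm is choiceless, $x^*$ depends only on the isomorphism type of $x$. We say that $x$ has been *canonised*.

*Proof.* For $x=\emptyset$, take all orderings. After each of the steps below we shrink the trellis, as follows. We compute $\mathrm{Aut}(x^*)$ on the ordered copy, which takes time $2^{O(n)}\|x\|^{O(1)}$ by [16]. We then find an order as in Lemma 4 by dynamic programming over the subsets of $[n]$, and permute $x^*$ and $\Lambda(x)$ accordingly.

*Adding an atom.* To canonise $(x,b)$, keep those words of $\Lambda(x)$ that have $b$ in the earliest possible position.

*Forgetting.* Suppose that $(x,o)$ is canonised for all $o$ in a non-empty set computed from $x$. The $o$ for which $(x,o)^*$ is least form one $\mathrm{Aut}(x)$-orbit. So the union of their cosets canonises $x$, and Lemma 5(a) gives its trellis.

*Pairs.* Let $x$ and $y$ be canonised. We canonise $(x,s)$ for all states $s$ of the trellis of $\Lambda(y)$, starting from the last level. The words accepted from a state $s$ at level $i$ form one orbit of the ordered group $\mathrm{Aut}(y^*)_{([i])}$. Thus, if the letter $b$ leads from $s$ to $s_b$, then $(s,b)$ and $(s_b,b)$ determine each other. On ordered copies this translation is computable. From $(x,s_b)$ we therefore obtain $(x,s_b,b)$, then $(x,s,b)$, and by forgetting $(x,s)$. Given $y^*$, the initial state and $y$ determine each other. This canonises $(x,y)$.

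*Sets.* Let the elements of $x$ be canonised. Their isomorphism types are ordered, so by iterated pairing we may assume that they are all isomorphic. For $S\subseteq B$, write $y\sim_S y'$ if some permutation supported in $S$ maps $y$ to $y'$. This holds exactly if some words in $\Lambda(y)$ and $\Lambda(y')$ agree wherever either has a letter outside $S$. The product automaton decides this. For $b\in S$, each $\sim_S$-class splits into at most $n$ classes of $\sim_{S-b}$.

We canonise pairs $(X,S)$ recursively, starting from $(x,B)$. Singletons are immediate. If $X$ is a single $\sim_S$-class, canonise $(X,S-b)$ for all $b\in S$, add the atom $b$, and forget it. If $X$ has several classes, pair $(C,S)$ with $(X\setminus C,S)$ for each class $C$, and forget $C$.

Each set $X$ that arises is a union of $\sim_{S-b}$-classes of $x$ within one $\sim_S$-class, for some $S$ and $b$. Hence there are $2^{O(n)}|x|$ calls. ∎

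The sets that arise in the last step, including those from the iterated pairing, form a splitting family on $x$. We use this in Section 8.

**Lemma 7.** *Given the trellis of $\Lambda=\beta G$, of size $2^{O(n)}$, and ordered generators of $H\le G$, the trellises of all cosets $\beta'H\subseteq\Lambda$ can be computed in time $(2^n[G:H])^{O(1)}$.*

*Proof.* For $i=n,\dots,0$, we compute the orbits of $H_{([i])}$ on the suffixes of words of $\Lambda$ after position $i$. Their number is at most $[G:H]$ times the width of $\Lambda$. Prefixing the orbits of level $i+1$ with the possible letters gives the $H_{([i+1])}$-orbits of level $i$. To decide whether two of these must be united, canonise the pair and test one word from each in the ordered copy. ∎

## 5 Patches and local maps

Fix a parameter $\ell$. From now on, *polynomial* means $2^{O(\ell)}$.

A *chart* on a set $Y$ is an injection $\gamma:Y\to\mathrm{HF}(B)$ with $|B|=O(\ell)$. Each ordering $\beta$ of $B$ gives a *frame* $\varphi=\beta^{-1}\gamma$, which labels all of $Y$ by ordered objects. A *patch* is a set $Y$ with a non-empty set of charts of polynomial total size. Its group $\mathrm{Aut}(Y)$ consists of the permutations of $Y$ that preserve the set of frames. Every set of size $O(\ell)$ is a patch, with the identity as its chart.

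Consider a relational structure of polynomial size, together with polynomially many patches in its universe. Every point counts as a patch. Each patch has a point as its *name*, which we add to its frames with a reserved label.

Fix a sufficiently large absolute constant $k$, and consider the $k$-pebble game in which pebbles are placed on frames. A position $(\bar\varphi,\bar\psi)$ is *legal* if $\varphi_i$ and $\psi_i$ have the same range for all $i$, and $\bigcup_i\psi_i^{-1}\varphi_i$ is a partial isomorphism. We write $\bar\varphi\equiv\bar\psi$, and say that the tuples have the same *type*, if Duplicator can keep the position legal forever. In that case, the restrictions of $\bigcup_i\psi_i^{-1}\varphi_i$ are called *local maps*.

Local maps can be inverted and, while pebbles are free, extended to further patches. By extending, we can express a local map in any frames of its domain, so local maps can also be composed. Every argument below involves only boundedly many patches at a time, which is why a constant $k$ suffices.

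There may be super-polynomially many frames. Nevertheless, the game can be solved.

**Lemma 8.** *In polynomial time one can compute, for each tuple $\bar\omega$ of at most $k$ charts, an object $s_{\bar\omega}$ over the disjoint union of their atoms, with the following property. Two tuples of frames have the same type exactly if the bijection of atoms given by their orderings maps one object to the other. Each $s_{\bar\omega}$ consists of a number and a trellis.*

*Proof.* Initially, let $s_{\bar\omega}$ be the substructure induced on the patches, with each element replaced by the tuple of its images under the charts (blank where undefined). This describes legality.

For $x\in\mathrm{HF}(B\uplus B')$, canonise $(x,B')$. Let $\exists B'.x$ consist of the ordered copy and the trellis of the induced orderings of $B$. A bijection carries one such object to another exactly if it extends to an isomorphism of the original objects.

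One round of the game is computed by attaching to $s_{\bar\omega}$, for each $i$, the set
$$\{\exists B_\omega.\,s_{\bar\omega[i:=\omega]}\mid\omega\text{ a chart}\}.$$
After each round, replace every $s$ by the trellis of $\Lambda(s)$ and the rank of $s^*$ among all current ordered copies. This preserves isomorphisms and bounds the size. A proper refinement either splits an isomorphism class of the objects $s_{\bar\omega}$ or at least halves one of their automorphism groups. So there are polynomially many rounds. ∎

### 5.1 Local groups

Let $W$ and $Y$ be unions of boundedly many patches and points. We write such unions by juxtaposition. We say that $Y$ is *invariant over* $W$ if local maps that fix $W$ pointwise map $Y$ onto itself. In that case
$$\Gamma(Y\mid W)=\{g\in\mathrm{Sym}(Y)\mid g\cup\mathrm{id}_W\text{ is a local map}\}$$
is a group. If $u$ names the patch $Y$, then $\Gamma(Y\mid u)\le\mathrm{Aut}(Y)$. The extension property gives two rules.

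- **(N)** If $Y$ and $Y'$ are invariant over $W$, then $\Gamma(YY'\mid W)$ projects onto $\Gamma(Y\mid W)$. Consequently $\Gamma(Y\mid WY')\trianglelefteq\Gamma(Y\mid W)$.
- **(C)** Let $W_1$ and $W_2$ be invariant over each other. If a perfect group $L$ lies in both $\Gamma(Y\mid W_1)$ and $\Gamma(Y\mid W_2)$, then it lies in $\Gamma(Y\mid W_1W_2)$.

For (C), extend $g_1,g_2\in L$ to local maps on $YW_1W_2$ such that $g_i$ fixes $W_i$ pointwise. Their commutator fixes both sets pointwise, and commutators generate $L$.

The next lemma extends (C) to unboundedly many patches.

**Lemma 9.** *Suppose the structure contains maps from a set $Z$ to patches $Y_1,\dots,Y_r$. Let $z\in Z$, and let $U_t$ be the set of elements with the same images as $z$ in $Y_1,\dots,Y_t$. Assume that each $U_t$ is a point of the structure, related to its members. Let $J_t$ be invariant over $W$, and let $Y_t$ be invariant over $WJ_t$.*

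*If a perfect group $L\le\Gamma(Y\mid W)$ lies in $\Gamma(Y\mid WJ_tY_t)$ for all $t$, then it lies in $\Gamma(Y\mid WU_r)$, where $U_r$ is fixed as a point. In particular, if the structure contains a map $Z\to Y$, then the image of $U_r$ is $L$-invariant.*

*Proof.* We show by induction on $t$ that $L\le\Gamma(Y\mid WU_tJ_sY_s)$ for all $s$. For $t=0$ this is the assumption. For the step, keep $W$ and $U_{t-1}$ fixed throughout. Rule (C) lets us fix $J_sJ_t$, then each of $J_sJ_tY_s$ and $J_sJ_tY_t$, and then $J_sJ_tY_sY_t$. A local map that fixes $U_{t-1}$ and all points of $Y_t$ also fixes $U_t$. ∎

### 5.2 Constructing new patches

**Lemma 10.** *Let $Y$ be a union of boundedly many patches with names $\bar u$, and let $G=\Gamma(Y\mid\bar u)$. In polynomial time one can compute an ordered copy $(Y^*,G^*)$ of $(Y,G)$, with generators.*

*Given an ordered $G^*$-set $X^*$ of polynomial size, one can construct the corresponding $G$-set $X$, as a patch whose group is the image of $G$. Invariant relations of bounded arity on $X^*\cup Y^*$ can be transferred to $X\cup Y$.*

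*Proof.* Treat tuples of charts as single charts. Select the charts $\omega$ for which $s_\omega^*$ is least, and the orderings in $\Lambda(s_\omega)$. The selected frames form one type, and they have a common range $Y^*$. The maps $\psi\varphi^{-1}$ between selected frames form $G^*$. The group $H=\mathrm{Aut}(s_\omega^*)$ acts on $Y^*$ as a subgroup of $G^*$.

For two selected charts $\gamma,\gamma'$, canonise their two trellises together with $\{(\gamma(y),\gamma'(y))\mid y\in Y\}$. In the ordered copy, pick one frame of each chart and compute $\psi\varphi^{-1}$. These elements and the image of $H$ generate $G^*$.

Let $X$ be the set of pairs $(\varphi,x)$, with $\varphi$ selected and $x\in X^*$, modulo $(\varphi,x)\approx(\psi,\psi\varphi^{-1}x)$. For a fixed chart and a fixed $x$, the classes are the cosets of the stabiliser $H_x$, which Lemma 7 computes. Whether two of them are equivalent, and whether a tuple of them satisfies an invariant relation, is decided in an ordered copy as above.

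In the chart $\omega$, encode an element of $X$ by the set of all pairs ($x$, trellis of a coset) that represent it. The permutations of $X$ that preserve the resulting frames are exactly those induced by a change of selected frame, that is, by $G$. ∎

We say that $W$ *pins* a set $Y$ if no local map that fixes $W$ pointwise moves an element of $Y$.

**Lemma 11.** *Let $Y$ be a named set in the structure that is pinned by boundedly many patches and points. Then $Y$ can be made a patch in polynomial time. If $Y$ was a patch before, then its new group is contained in the old one.*

*Proof.* Take all tuples $\bar\omega$ of charts of the given kinds that pin $Y$, with the name of $Y$ included. Each gives a chart $y\mapsto s_{\bar\omega y}$. If $f$ preserves the new frames, then there are $\bar\varphi,\bar\psi$ with $\bar\varphi y\equiv\bar\psi f(y)$ for all $y$. If $Y$ was a patch, extend $\bar\varphi\equiv\bar\psi$ to $Y$. Since $Y$ is pinned, this extension is $f$. ∎

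**Stages.** Adding new sets and patches may shrink the local groups from which they were built. We therefore use the following convention. The structure is enlarged in a bounded number of stages, each computed from the earlier stages and their types. After each addition we recompute the types. If the types used for some stage have become finer, we rebuild from the first such stage.

Obsolete material stays in the structure under its own labels, so types only become finer. By the bound on refinements in Lemma 8, a stage is rebuilt only polynomially often while its predecessors are kept. The total time is thus polynomial. *We may therefore assume that additions change none of the earlier local groups.*

## 6 Product forms

Let $T$ be a non-abelian simple group. We define a *weight* $w(T)$ and a set $\Delta(T)$ on which $\mathrm{Aut}(T)$ acts faithfully.

- If $T\cong\mathrm{Alt}_m$ with $m\ge7$, then $w(T)=m$, and $\Delta(T)$ is the set of its $m$ subgroups of index $m$.
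- Otherwise $w(T)=\log|T|$, and $\Delta(T)$ is the set of its generating pairs.

The weight $w(G)$ of a group is the sum of the weights of its non-abelian composition factors. It is subadditive on subdirect products. There is a constant $c_1$ with
$$w(G)\le c_1(n-1)\quad\text{for all }G\le\mathrm{Sym}_n.\tag{2}$$
For primitive groups this follows from (G1). Otherwise, apply induction to the action on an invariant partition and to the actions of its kernel on the parts.

Call a group *admissible* if all its non-abelian simple sections are sections of $\mathrm{Sym}_\ell$. This class is closed under subgroups, quotients and extensions. By (2), each composition factor of an admissible group has weight $O(\ell)$.

Fix a chief series of a group $K$. The *markers* of $K$ are the elements of the sets $\Delta(T)$, where $T$ ranges over the simple direct factors of the non-abelian chief factors. The group $K$ acts on its markers with solvable kernel. If $K\trianglelefteq G$, we refine a chief series of $G$ through $K$, so that $G$ acts on the markers too.

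*Every family of sets $\Delta(T)$ of total weight $O(\ell)$ is a patch.* To see this, note that a generating pair orders $T$ by least words, and hence orders $\Delta(T)$. We keep this ternary relation with the markers. A chart selects one pair in each set of the second kind, so there are $2^{O(\ell)}$ charts. Its atoms are the factors and the markers of the first kind. Any other marker is encoded by its factor and its position in the selected order.

**Lemma 12** (see Appendix). *There is a constant $c_0$ with the following property. Call a primitive group on $Y$* slim *if all but one of its non-abelian composition factors have total weight at most $c_0\log|Y|$. Then every primitive group that is not slim preserves a decomposition $Y=Y_1\times\dots\times Y_r$ with $r\ge2$ and $|Y_i|\ge2$. On an ordered set, such a decomposition can be found in polynomial time.*

**Lemma 13** (see Appendix). *Let $N\trianglelefteq K\trianglelefteq G$ with $G$ primitive on $Y$, and let $\widetilde N$ be the normal closure of $N$ in $G$. If the orbits of $N^\infty$ have size $o$, then $w(N)\log|Y|\le w(\widetilde N)\log o$.*

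A patch is *standard* if its group is admissible, its charts have at most $c_*\ell$ atoms, and its size is at most $2^{c_*\ell}$. Here $c_*$ is an absolute constant, fixed by the next proof.

Let $|Z|\le2^\ell$. A *product form* on $Z$ is a surjection $Z\to\prod_{p\in I}Z_p$, where $I\ne\emptyset$ and each $Z_p$ is a standard patch with at least two elements. The index set $I$ is unordered, and $|I|\le\ell$.

**Lemma 14.** *Let $Y$ be a patch with admissible group $G$, where $2\le|Y|\le2^\ell$. Then a product form on $Y$ can be computed in polynomial time. If $G$ is not primitive, the form is not injective. If $G$ is primitive but not slim, it has at least two coordinates.*

The point is that $c_*$ does not depend on the constants in the size of the given patch.

*Proof.* On the ordered copy, maintain a $G^*$-invariant family of quotients of $Y^*$ such that $Y^*$ maps onto their product. Start with $Y^*$ alone. If the stabiliser of a member acts on it imprimitively, pass to a proper non-trivial invariant quotient. If the action is primitive but not slim, split the member by Lemma 12. In both cases, treat the whole orbit of the member equivariantly. When this process stops, realise the family by Lemma 10.

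Each coordinate $Y'$ is now a patch whose group is slim and admissible. The weight of this group is at most $(c_0+c_1)\ell$. Realise its markers, and make them a patch as described above. By (G2), the markers and four suitable points pin $Y'$.

Give $Y'$ new charts by Lemma 11, using only these tuples. The number of new charts, their number of atoms, and the sizes of their trellises depend only on the weight and on $|Y'|$. We renumber the ranks that occur in them consecutively. This gives an absolute constant $c_*$. ∎

## 7 Merging product forms

The core of the proof is that $\ell$ unordered alternatives can be replaced by a single one, with no growth in size.

**Theorem 15.** *Let $|Z|\le2^\ell$ and $1\le|D|\le\ell$. Given a product form $Z\to Z_j=\prod_{p\in I_j}Z_p$ for each $j\in D$, a choiceless algorithm computes a single product form on $Z$ in polynomial time.*

We take the sets $I_j$ to be disjoint. Our structure contains $Z$, the patches $D$, $I_j$ and $Z_p$, and the natural maps between them. Everything constructed below is added in stages, with its name and its natural relations. Put $G_p=\Gamma(Z_p\mid p)$.

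In four situations, the algorithm simplifies its input and restarts. The first two are the following.

- **(R1)** The indices $p$ do not all have the same type. Keep only those of the least type, and delete every $j$ for which none is left.
- **(R2)** $G_p$ is not both primitive and slim. Replace each $Z_p$ by the form that Lemmas 10 and 14 give for $G_p$.

Each of the four restarts decreases $(|Z|,\ \sum_j|Z_j|,\ -\sum_j|I_j|)$ lexicographically, so there are polynomially many restarts. Assume now that (R1) and (R2) do not apply. Any index can then be sent to any other by a local map, so the case distinctions below are uniform in $p$ and $j$.

### 7.1 Bundling the coordinates of one form

If $G_p$ has a composition factor $T$ with $w(T)>c_0\log|Z_p|$, then $T$ occurs only once, and we let $\Delta_p$ be its set of markers. Otherwise put $\Delta_p=\emptyset$. The remaining composition factors have total weight at most $2c_0\log|Z_p|$.

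For $p\in I_j$, rule (N) shows that $\Gamma(\Delta_p\mid DI_j)$ is either trivial or almost simple with socle $T$. In the latter situation, define for $p,p'\in I_j$
$$p\sim p'\iff\Gamma(\Delta_{p'}\mid DI_j\Delta_p)=1.$$
By (G3), this is an equivalence relation, and $p\not\sim p'$ implies $\Gamma(\Delta_p\Delta_{p'}\mid DI_j)\ge T\times T$. Let $t$ be the size of the $\sim$-classes.

We are in the *heavy case* if $\sim$ is defined and $w(T)>(c_0+c_1)\,t\log|Z_p|$. Then the $\sim$-classes are called *bundles*. Otherwise we are in the *light case*, and each $I_j$ is a single bundle. Let $J_j$ be the set of bundles in $I_j$, each regarded as a point. For a bundle $q$, put $Y_q=\prod_{p\in q}Z_p$.

**Lemma 16.** *$Y_q$ can be made a patch. Let $G_q=\Gamma(Y_q\mid q)$ and $K_q=\Gamma(Y_q\mid Dq)\trianglelefteq G_q$. In the light case, $w(K_q)=O(\log|Y_q|)$. In the heavy case, $T$ occurs exactly once in $G_q$, and the other composition factors have total weight $O(\log|Y_q|)$.*

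*Proof.* Let $X\subseteq q$ be a set of representatives for $\sim$, or let $X=\emptyset$ if $\sim$ is undefined. Take the markers of all $G_p$ with $p\in q$, but omit $\Delta_p$ for $p\notin X$. Their total weight is $O(\ell)$ in both cases, so they form a patch. We add these patches for all $X$.

A local map that fixes such a patch and $DI_j$ pointwise fixes all markers of each $G_p$ with $p\in q$. It therefore acts on $Z_p$ within a solvable normal subgroup of $G_p$. Since $Y_q$ is a full product, (G2) gives four points of $Y_q$ that project to a base of this subgroup in every coordinate. So $Y_q$ is pinned, and Lemma 11 applies.

In the light case, consider $K_q$. Its action on $I_j$ has weight $O(|I_j|)$ by (2). The action of the kernel on $\bigcup_{p\in X}\Delta_p$ has weight at most $|X|w(T)=O(\log|Y_q|)$. What remains is a subdirect product of subnormal subgroups of the $G_p$ that are trivial on $\Delta_p$. It has weight at most $2c_0\log|Y_q|$.

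In the heavy case, let $G_q^0$ be the subgroup of $G_q$ that fixes every coordinate. Then $w(G_q/G_q^0)\le c_1t<w(T)$. The group $G_q^0$ is a subdirect product of normal subgroups of the $G_p$. So its factors other than $T$ have total weight at most $c_0\log|Y_q|$.

For distinct $p,p'\in q$, the action of $G_q^0$ on $\Delta_p\Delta_{p'}$ contains and normalises the diagonal group $\Gamma(\Delta_p\Delta_{p'}\mid DI_j)$. Hence it does not contain $T\times T$. By (G3), the kernel on $\Delta_p$ is trivial on every $\Delta_{p'}$, so $T$ occurs once. ∎

The group $G_q$ is admissible, since it embeds in $G_p\wr\mathrm{Sym}_\ell$. The third restart is the following.

- **(R3)** $G_q$ is not primitive. Replace the coordinates of each bundle $q$ by the form that Lemmas 10 and 14 give for $G_q$ on $Y_q$.

From now on, all $G_q$ are primitive.

### 7.2 Matching bundles of different forms

In this subsection we are in the heavy case. Suppose that $T$ occurs exactly once in a group $G$. The normal subgroups in which it occurs are then closed under intersection, so there is a smallest one, $L(G)$. It is perfect and characteristic. By induction along a subnormal series, *a subnormal subgroup contains $L(G)$ exactly if $T$ occurs in it*. Put $L_q=L(G_q)$. This group is transitive on $Y_q$.

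**Lemma 17.** *For $q\in J_j$ and every $j'\in D$, we have $L_q\le\Gamma(Y_q\mid DJ_jJ_{j'})$.*

*Proof.* Suppose not. Let $H=\Gamma(J_jJ_{j'}\mid D)$, let $H_0$ be its kernel on $J_j$, and let $O$ be the $H$-orbit of $q$. All bundles have the same type, so all orbits of $H$ have size $|O|$.

For $r\in O$, let $\rho_r:G_r\to\mathrm{Aut}(T)$ be the action on the chief factor $T$. The group $\Gamma(Y_r\mid DJ_jJ_{j'})$ is subnormal in $G_r$, and $T$ does not occur in it. So it lies in $\ker\rho_r$. Extending elements of $H_0$ to $Y_r$ and applying $\rho_r$ therefore defines a homomorphism $H_0\to\mathrm{Aut}(T)$. Call its kernel $C_r$.

For $r\ne r'$, the joint image contains $T\times T$, because $T$ occurs twice in $\Gamma(Y_rY_{r'}\mid DI_j)$. By (G3), $(H_0/\bigcap_rC_r)^\infty\cong T^{|O|}$. Since $H$ permutes the $C_r$ transitively, this is a chief factor of $H$.

Now $H$ is a subdirect product of groups of degree $|O|$, so each of its chief factors is isomorphic to a chief factor of one of them. Thus $|T|^{|O|}$ divides $|O|!$. This is impossible, since the exponent of every prime in $|O|!$ is less than $|O|$. ∎

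Call $q\in J_j$ and $q'\in J_{j'}$ *linked* if $T$ occurs only once in $\Gamma(Y_qY_{q'}\mid DJ_jJ_{j'})$. By Lemma 17, they are not linked exactly if
$$L_q\le\Gamma(Y_q\mid DJ_jJ_{j'}Y_{q'}).\tag{3}$$
Distinct bundles of the same form are not linked.

**Lemma 18.** *Being linked is an equivalence relation. If $q$ and $q'$ are linked, then $T$ does not occur in $\Gamma(Y_q\mid DqY_{q'})$.*

*Proof.* Let $q'$ be linked to both $q$ and $q''$, and put $W=DJ_jJ_{j'}J_{j''}$. By Lemma 17 and (C), $T$ occurs in all three projections of $\Gamma(Y_qY_{q'}Y_{q''}\mid W)$. By (N), it occurs in neither $\Gamma(Y_q\mid WY_{q'})$ nor $\Gamma(Y_{q''}\mid WY_{q'})$. So it occurs once in the whole group. If $q$ and $q''$ were not linked, then (3) and (C) would give $L_q\le\Gamma(Y_q\mid WY_{q''})$, which is a second occurrence. This proves transitivity.

For the second statement, note that $q'$ is the only bundle in $J_{j'}$ linked to $q$. So $Y_{q'}$ is invariant over $Dq$, and the group in question is normal in $K_q$. If $T$ occurred in it, it would contain $L_q$. Lemma 17 and (C) would then give (3). ∎

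### 7.3 Each class of bundles gives a patch

In the heavy case, a *class* is an equivalence class of linked bundles. In the light case, all bundles form a single class. In either case, a class $a$ contains at most one bundle of each form. So over $D$, fixing the point $a$ is the same as fixing any bundle in $a$. Let $Q_a$ be the image of $Z$ in $\prod_{q\in a}Y_q$.

In order to apply Lemma 9, we add some fibres as points. Let $R$ range over all unions of some of the sets $J_j$ and a subset of one further $J_j$. For every class $a$, add the fibres of $Z\to\prod_{q\in R\cap a}Y_q$ and of $Z\to\prod_{q\in R\setminus a}Y_q$. There are polynomially many of them. They include all sets $U_t$ that arise when bundles are listed one form at a time.

**Lemma 19.** *$Q_a$ can be made a patch.*

*Proof.* For the analysis only, number the bundles in $a$ as $1,\dots,r$. Then $K_t=\Gamma(Y_t\mid Da)$.

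*Identifying markers.* Realise the markers of each $K_t$. Identify a non-abelian chief factor of $K_s$ with one of $K_t$ if they have the same centraliser in $\Gamma(Y_sY_t\mid Da)$. Both are then canonically isomorphic to the socle of the quotient by this centraliser, so their markers are identified as well. The groups on three patches show that these identifications are transitive and compatible. Distinct chief factors of the same $K_t$ are never identified. Lemma 10 computes the identifications. Let $M_a$ be the resulting family of markers.

*Bounding the weight of $M_a$.* For $t\ge2$, put
$$N_t=\bigcap_{s<t}\Gamma(Y_t\mid DaY_s)\ \trianglelefteq\ K_t.$$
Let $F$ be a non-abelian chief factor of $K_t$. If $\Gamma(Y_t\mid DaY_s)$ centralises $F$, then the action on $F$ factors through $K_s$, and $F$ is identified with a chief factor of $K_s$.

A normal subgroup that does not centralise $F$ induces all inner automorphisms of $F$. By taking commutators, we see that such subgroups are closed under intersection. So if $F$ is identified with no earlier factor, then $N_t$ does not centralise it. The factors that are new at step $t$ therefore have total weight at most $w(N_t)$.

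The normal closure of $N_t$ in $G_t$ has weight $O(\log|Y_t|)$ by Lemma 16. In the light case, this is because it lies in $K_t$. In the heavy case, it is a product of normal subgroups of $K_t$ in which $T$ does not occur, by Lemma 18. Lemma 13 now gives $w(N_t)=O(\log o_t)$, where $o_t$ is the orbit size of $N_t^\infty$.

Apply Lemma 9 to $L=N_t^\infty$, with $W=Da$ and empty sets $J_s$. It shows that every fibre of $Z\to Y_1\times\dots\times Y_{t-1}$ has at least $o_t$ images in $Y_t$. Hence $\prod_to_t\le|Z|$. The weight of $M_a$ is thus at most
$$w(K_1)+\sum_{t\ge2}w(N_t)=O(\ell).$$
So $M_a$ is a patch, and we add it.

*Pinning $Q_a$.* If $K_t=1$, then $Da$ pins $Y_t$. Otherwise $K_t$ is transitive, and its primitive quotients separate the points of $Y_t$. This is because their common refinement is $G_t$-invariant and $G_t$ is primitive. Let $\mathcal P$ be the set of all these quotients, for all $t$. Viewed as partitions of $Z$, they are preserved by all local maps that fix $Da$.

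Let $\mathcal S\subseteq\mathcal P$ be maximal such that $Z\to\prod_{P\in\mathcal S}P$ is onto. On each $P\in\mathcal S$, the local maps that fix $DaM_a$ act within a solvable normal subgroup of a primitive group. By (G2) and surjectivity, there are $z_1,\dots,z_4\in Z$ that project to a base of this subgroup in every $P\in\mathcal S$. A local map that fixes $DaM_az_1\dots z_4$ thus keeps each element of $Z$ in its $\mathcal S$-fibre.

Now let $P\in\mathcal P\setminus\mathcal S$ be a quotient of $Y_t$. For $y\in P$, let $\Phi(y)$ be the set of $\mathcal S$-fibres that meet the preimage of $y$. By the extension property, the relation $\Phi(y)=\Phi(y')$ is $K_t$-invariant. By the maximality of $\mathcal S$, the map $\Phi$ is not constant. By primitivity, it is injective.

The local maps just considered preserve $\Phi(y)$, so they fix $y$. Hence $DaM_az_1\dots z_4$ pins every $Y_t$, and therefore pins $Q_a$. Lemma 11 applies. The algorithm tries all quadruples, so it never needs $\mathcal S$ or the numbering. ∎

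### 7.4 Different classes are independent

*Proof of Theorem 15.* The group $K_a=\Gamma(Q_a\mid Da)$ is a subdirect product of the $K_q$ with $q\in a$. It is normal in $G_a=\Gamma(Q_a\mid a)$, and the quotient is a section of $\mathrm{Sym}(D)$. So $G_a$ is admissible.

In the light case there is only one class. We output the form that Lemmas 10 and 14 give for $Q_a$.

In the heavy case, $T$ occurs once in $K_a$, by Lemma 18. Put $L_a=L(K_a)\trianglelefteq G_a$. For $q\in a$, the image of $L_a$ on $Y_q$ contains the transitive group $L_q$. So $L_a$ has no fixed points.

Let $q'\in J_{j'}$ be a bundle outside $a$. The group $\Gamma(Q_a\mid DaJ_{j'}Y_{q'})$ is subnormal in $K_a$ by (N), and $T$ occurs in it by (3). So it contains $L_a$. Apply Lemma 9 to the list of all bundles outside $a$. It shows that the image of $Z$ in $\prod_bQ_b$ is invariant under $L_a$ acting on the coordinate $a$ alone. This holds for every $a$. In particular, there are at most $\log|Z|\le\ell$ classes.

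If the groups $L_a$ are transitive, then $Z\to\prod_aQ_a$ is onto. We apply Lemmas 10 and 14 to each $Q_a$ and output all resulting coordinates. Otherwise we use the last restart.

- **(R4)** The groups $L_a$ are intransitive. Replace $Z$ by its image in $\prod_aQ_a/L_a$, and $D$ by the set of classes. As the new forms, take those that Lemmas 10 and 14 give for the $G_a$-sets $Q_a/L_a$.

By the invariance just proved, the new set $Z$ is smaller than the old one. A product form on it is also a product form on the old set.

The input patches are standard after every restart, and there are boundedly many stages. So all implied constants are absolute, and the algorithm runs in polynomial time. ∎

## 8 Proving the main theorem

*Proof of Theorem 2.* Put $\ell=\lceil\log n\rceil+d+1$. A *tower* on a set $X$ is a tree of subsets, with root $X$ and singleton leaves, in which each inner node carries a product form whose fibres are its children. A tower has fewer than $2|X|$ nodes and uses only standard patches. Its size is therefore bounded by a fixed polynomial.

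For $t=0,\dots,n$ and all vertices $v$, we compute a tower on the ball $B_t(v)$ of radius $t$. The case $t=0$ is trivial. Let $D$ consist of $v$ and its neighbours, so that $B_{t+1}(v)=\bigcup_{j\in D}B_t(j)$. We build the new tower from the root downwards. It suffices to find a product form on a given set $U\subseteq B_{t+1}(v)$ with $|U|\ge2$.

Each $j\in D$ whose ball meets $U$ supplies one such form.

- If $U\not\subseteq B_t(j)$, take the map $U\to\{0,1\}$ that tests membership in $B_t(j)$.
- If $U\subseteq B_t(j)$, take the lowest node of the tower on $B_t(j)$ that contains $U$. At least one and at most $\ell$ of its coordinates are non-constant on $U$. For each of them, mark the image of $U$. By Lemma 10, this image is a patch with admissible group, so Lemma 14 gives a product form on $U$. Merge these forms by Theorem 15.

Now merge the forms supplied by the different $j$, again by Theorem 15. In total there are polynomially many calls, each on inputs of a fixed polynomial size. Since the graph is connected, we obtain a tower on $V$ for every vertex $v$.

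It remains to pass from towers to a splitting family. Each chart of a patch $Z_p$ gives a splitting family on $Z_p$, by the remark after Lemma 6. Let $\mathcal F_p$ be the union of these families. For a node $U$ with form $U\to\prod_{p\in I}Z_p$, take all sets
$$\{z\in U\mid z_i=y_i\text{ for all }i\in S,\text{ and }z_p\in F\},$$
where $y\in U$, $S\subsetneq I$, $p\in I\setminus S$ and $F\in\mathcal F_p$. There are polynomially many such sets, and they include $U$. Each of them is either a child of $U$ or the disjoint union of two others. The union over all nodes of all the towers on $V$ is a splitting family, and it is computed in time $2^{O(\ell)}=(2^dn)^{O(1)}$. ∎

*Proof of Theorem 1.* Recover the base graph as in Section 3, apply Theorem 2, and then apply Proposition 3. Since $n$ and $2^{d-1}$ are at most $|\mathfrak G^S|$, the running time is polynomial in the size of the input. ∎

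## 9 Conclusion and future research

No family of base graphs makes the CFI-query hard for Choiceless Polynomial Time. In particular, lower bounds for symmetric XOR-circuits cannot be extended to a lower bound against all CPT-programs for this query.

Three questions remain. We have not decided whether the restricted algorithms of [13] suffice for hypercubes. The exponent of our algorithm is large, and we have not tried to optimise it. Finally, Theorem 2 is an elementary statement about graphs, and it would be interesting to prove it without the classification of finite simple groups.

## 10 Appendix

### 10.1 Every permutation group has a small trellis

*Proof of Lemma 4.* For $G\le\mathrm{Sym}(B)$ and a linear order on $B$, put
$$\kappa(b)=\frac{|G|}{|G_{(\le b)}|\,|G_{(\ge b)}|}.$$
This bounds (1) at the cut after $b$. By induction on $|B|$, we find an order with $\kappa(b)\le2^{O(|B|)}$ for all $b$.

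Assume $G\neq 1$. Let $M$ be a minimal normal subgroup, and let $s$ be the number of points it moves. We shall divide these points $G$-invariantly into *parts* of size at least two. Collapsing each part gives a set $B'$ with $|B'|\le|B|-s/2$. Let $G'$ be the induced group on $B'$, and let $K$ be the kernel. Order $B'$ by induction, and expand each part into an interval. It suffices to show that $\kappa(b)\le2^{O(s)}\kappa'(b')$, where $b'$ is the image of $b$.

For a set $\mathcal A$ of parts, let $e(\mathcal A)$ be the order of the group induced on $\bigcup\mathcal A$ by the elements that stabilise each part in $\mathcal A$. Let $\mathcal A_\le$ and $\mathcal A_\ge$ be the sets of parts up to $b'$ and from $b'$ on. Then $|G_{(\le b)}|\ge|G'_{(\le b')}|\,|K|/e(\mathcal A_\le)$, and symmetrically for $G_{(\ge b)}$. Hence
$$\kappa(b)\le\kappa'(b')\,e(\mathcal A_\le)\,e(\mathcal A_\ge)/|K|.\tag{4}$$

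Call a non-trivial $M$-orbit $O$ *natural* if $M^O=\mathrm{Alt}(O)$ and $|O|\ge7$.

**Claim.** *If $O$ is not natural, then the normaliser of $M^O$ in $\mathrm{Sym}(O)$ has order $2^{O(|O|)}$.*

This order is at most $|O|\,|\mathrm{Aut}(M^O)|$. If $M$ is abelian, then $|\mathrm{Aut}(M^O)|\le|O|^{\log|O|}$. Otherwise $M^O=T^u$ for a non-abelian simple group $T$. Let $\mu$ be the least degree of a non-trivial action of $T$.

Choose factors one at a time, each enlarging the orbits, until $v$ of them generate a transitive group. Then $\mu^v\le|O|$. The other factors centralise a transitive group, so $|T|^{u-v}\le|O|$. In particular $u\le2\log|O|$. There are three cases.

- If $v\ge2$, then $|T|^v\le\mu^{\mu v}\le|O|^{\sqrt{|O|}}$.
- If $v=1<u$, then $|T|^u\le|O|^2$.
- If $u=1$, apply (G1) to a primitive quotient of $O$. If that quotient is the natural action of $\mathrm{Alt}_m$ with $m\ge7$, then its blocks are non-trivial, and so $|O|\ge m(m-1)$.

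In each case $|T|^u=2^{O(|O|)}$. Since $|\mathrm{Aut}(T^u)|\le u!\,|T|^{2u}$, the claim follows.

First take the non-trivial $M$-orbits as parts. If none of them is natural, then $e(\mathcal A)=2^{O(s)}$, and (4) finishes the proof. Otherwise $M=(\mathrm{Alt}_m)^r$. An element that stabilises a natural orbit acts on it according to the automorphism it induces on the corresponding factor. So $e(\mathcal A)\le2^{O(s)}(m!)^r$.

This bound is again $2^{O(s)}$ if some non-trivial orbit is not natural, because $M$ then acts faithfully on the union of such orbits. It is also $2^{O(s)}$ if each factor has $t\ge\log m$ natural orbits, because then $s\ge rtm$.

In the remaining case, the factors have disjoint supports, each consisting of $t<\log m$ natural orbits. Take these supports as the parts instead. Each part is a grid with $t$ rows and $m$ columns, on which its stabiliser acts within $\mathrm{Sym}_t\times\mathrm{Sym}_m$. Order each part column by column. We have $e(\mathcal A)\le(m!\,t!)^{|\mathcal A|}$ and $|K|\ge(m!/2)^r$. If $b$ lies in no part, then (4) suffices.

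If $b$ lies in column $i$ of a part, then the corresponding factor of $M$ can still permute the later columns, or the earlier ones. This enlarges the two stabilisers by factors of at least $(m-i)!/2$ and $(i-1)!/2$. Therefore
$$\frac{\kappa(b)}{\kappa'(b')}\le\frac{4\,(m!\,t!)^{r+1}}{(m!/2)^r\,(m-i)!\,(i-1)!}\le4m\,2^{m+r}(t!)^{r+1}=2^{O(s)}.\qquad∎$$

### 10.2 Primitive groups are slim or decomposable

*Proof of Lemma 12.* Suppose first that the socle $T^r$ of $G$ is non-abelian. By (G3) and (2), $w(G)\le r\,w(T)+c_1(r-1)$. So $G$ is slim if $r=1$ or $|Y|\ge|T|^{r/2}$. Otherwise (G4) gives the decomposition. Its $i$-th coordinate is the set of orbits of the product of all factors except the $i$-th.

Now let $G=V\rtimes H$ be affine, with $H$ irreducible. Suppose that $H$ permutes the summands of a proper direct decomposition of $V$, and let $v\ne0$ lie in a summand. Then the linear matroid on the orbit of $v$ is disconnected. The spans of its components form an invariant direct decomposition, which we find by trying all $v$.

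It remains to show that $G$ is slim if $H$ is a primitive linear group. We follow the standard analysis of such groups (see, for example, [7]). Let $F$ be a maximal subfield of $\mathrm{End}(V)$ normalised by $H$, and put $m=\dim_FV$. We may assume $F^\times\le H$, since this changes no non-abelian composition factor. Let $H_0=C_H(F)$. The quotient $H/H_0$ is cyclic.

Let $J\trianglelefteq H$ with $F^\times\le J\le H_0$. By Clifford's theorem and primitivity, $J$ spans a simple algebra. By the maximality of $F$, its centre is $F$. So it is a matrix algebra $M_b(F)$, and $Z(J)=F^\times$.

Choose such subgroups $J_1,J_2,\dots$ in turn, each minimal subject to being non-scalar and centralising the earlier ones. Stop when their common centraliser in $H_0$ is $F^\times$. Their algebras $M_{b_i}(F)$ commute, so $\prod_ib_i\le m$, with all $b_i\ge2$. The group $H_0/F^\times$ is a subdirect product of the groups $H_i=H_0/C_{H_0}(J_i)\le\mathrm{PGL}_{b_i}(F)$.

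Renumber so that $b_1$ is largest. Then $\sum_{i\ge2}b_i^2\le b_1\sum_{i\ge2}b_i\le m$. So the groups $H_i$ with $i\ge2$ have total weight at most $\log|V|$.

The group $H_1$ acts with abelian kernel on $J_1/F^\times$, which is a minimal normal subgroup of $H/F^\times$. There are two cases.

- $J_1/F^\times$ is abelian. Representatives of its elements are eigenvectors for conjugation by $J_1$, with distinct characters. So they are linearly independent, and $|J_1/F^\times|\le b_1^2$. Hence $w(H_1)=O(\log^2b_1)=O(m)$.
- $J_1/F^\times=T^r$ is non-abelian. Then $w(H_1)\le r\,w(T)+c_1(r-1)$. If $r=1$, then $T$ is the permitted exception. If $r\ge2$, the preimages of the factors span commuting semisimple algebras that generate $M_{b_1}(F)$. Each of them is thus isomorphic to $M_e(F)$, where $e^r=b_1$. So $r\log|T|\le re^2\log|F|\le2\log|V|$.

In both cases $G$ is slim, for a suitable absolute constant $c_0$. ∎

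### 10.3 Weight forces large orbits

*Proof of Lemma 13.* We may assume $w(N)>0$, so $K$ is transitive. Take a chief series of $G$ through $\widetilde N$ and $K$. Each non-abelian factor below $\widetilde N$ is a product $F_1\times\dots\times F_s$ of chief factors of $K$, which $G$ permutes transitively. The weight of $N$ is the total weight of all those $F_i$ that $N$ does not centralise. So for one factor of the series, the set $X$ of such indices satisfies $|X|/s\ge w(N)/w(\widetilde N)$.

As noted in the proof of Lemma 19, the normal subgroups of $K$ that do not centralise $F_i$ are closed under intersection. Let $L_i$ be the smallest of them. Then $G$ permutes the $L_i$, and $L_i\le N^\infty$ for $i\in X$.

For $A\subseteq[s]$, put $L_A=\prod_{i\in A}L_i$, and let $f(A)$ be the logarithm of the orbit size of $L_A$. The function $f$ is $G$-invariant, and $f([s])=\log|Y|$ by primitivity. For $y\in Y$, we have
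$$f(A\cup\{i\})-f(A)=\log\,[L_i:L_i\cap L_AK_y].$$
This difference does not increase as $A$ grows. Hence
$$f(A)\ge\sum_{i\in A}\bigl(f([i])-f([i-1])\bigr).$$
Averaging this inequality over all $G$-translates $A$ of $X$ gives
$$\log o\ \ge\ f(X)\ \ge\ \frac{|X|}{s}\log|Y|\ \ge\ \frac{w(N)}{w(\widetilde N)}\log|Y|.\qquad∎$$
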